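\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\X}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\D}{\mathcal D}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sing}{Sing}

\title{Constant scalar curvature K\"ahler metrics on smoothings of semi-log canonical varieties, and the formation of Poincar\'e cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study one-parameter degenerations of compact K\"ahler manifolds to a semi-log canonical, possibly reducible, central fibre. If the Mabuchi functional of the central fibre is coercive, we prove that every nearby fibre admits a constant scalar curvature K\"ahler metric, with uniformly bounded energy and entropy. For semistable degenerations without triple points, we also glue constant scalar curvature metrics of Poincar\'e type on the components. This exhibits them as limits of such metrics on compact manifolds.
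\end{abstract}

\section{Introduction}

Let $(\X,\Omega)$ be a normal K\"ahler space of dimension $n+1$. Let $\pi:\X\to\Delta$ be a proper flat map to a disc, with connected fibres $X_t$, which is smooth over the punctured disc. We call $\pi$ a \emph{semi-log canonical (slc) degeneration} if $K_\X$ is $\mathbb Q$-Cartier, $X_0$ is reduced and $(\X,X_0)$ is log canonical. In the algebraic setting these are the $\mathbb Q$-Gorenstein smoothings of slc varieties.

Let $Y_i$ be the normalizations of the components of $X_0$, with conductors $D_i$. Each pair $(Y_i,D_i)$ has an average scalar curvature
$$\bar s_i=-2\pi n\,\frac{(K_{Y_i}+D_i)\cdot[\Omega]^{n-1}}{Y_i\cdot[\Omega]^n}.$$
It also has a Mabuchi functional $M$ with cone angle zero along $D_i$. We recall $M$, the entropy $H$ and Aubin's energy $J$ in Section~\ref{setup}. Our main result is an existence theorem for constant scalar curvature K\"ahler (cscK) metrics.

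\begin{thm}\label{A}
Let $\pi:\X\to\Delta$ be an slc degeneration. Assume that
\begin{enumerate}[(i)]
\item the numbers $\bar s_i$ are all equal;
\item there are $\delta,C_0>0$ such that $M(\vp)\ge\delta J(\vp)-C_0$ for all bounded $\Omega$-plurisubharmonic functions $\vp$ on each $Y_i$.
\end{enumerate}
Then for every sufficiently small $t\ne0$, the class $[\Omega|_{X_t}]$ contains a unique cscK metric. The energy $J$ and the entropy $H$ of its potential are bounded independently of $t$. No volume escapes into $\Sing X_0$ as $t\to0$.
\end{thm}

Together, the two hypotheses say that the Mabuchi functional of $X_0$ is coercive. If (i) fails, that functional can be made arbitrarily negative by adding a constant to the potential on one component. The class $[\Omega]$ need not be rational or related to the canonical class.

The second result describes the degeneration when the components carry metrics of Poincar\'e type, that is, with cusp singularities along $D_i$.

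\begin{thm}\label{B}
Let $n\ge2$, let $\X$ be smooth, and let $X_0=\sum Y_i$ be a reduced simple normal crossing divisor without triple points. Suppose that each $Y_i\setminus D_i$ has a cscK metric $\om_i$ of Poincar\'e type in $[\Omega|_{Y_i}]$, all with the same scalar curvature. Suppose also that no non-zero holomorphic vector field on $Y_i$ tangent to $D_i$ has a zero. Then for all small $t\neq0$ there is a cscK metric $\om_t\in[\Omega|_{X_t}]$ such that
\begin{enumerate}[(i)]
\item $\om_t\to\om_i$ smoothly on compact subsets of $Y_i\setminus D_i$;
\item the curvature of $\om_t$ and its covariant derivatives are uniformly bounded;
\item at points tending to a connected component $D$ of $\Sing X_0$, the metric $\om_t$ is asymptotic, on local covers, to the product of a hyperbolic plane with a cscK metric on $D$.
\end{enumerate}
\end{thm}

The divisor $D$ may have holomorphic vector fields, and the cscK metrics induced on it from the two sides need not agree.

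\begin{cor}\label{C}
Let $D$ be a smooth fibre of a holomorphic map from a compact K\"ahler manifold $Y$, $\dim Y\ge2$, onto a curve. Suppose that no non-zero holomorphic vector field tangent to $D$ has a zero. Then every cscK metric of Poincar\'e type on $Y\setminus D$ is a locally smooth limit of cscK metrics on compact manifolds.
\end{cor}

These results continue three lines of work.

\paragraph{Degeneration of K\"ahler--Einstein metrics}
For curves, the pinching of hyperbolic metrics to cusps was described by Wolpert \cite{Wol}. For canonically polarized manifolds the corresponding results are due to Tian \cite{Tian} without triple points, to Ruan \cite{Ruan} for normal crossings, and to Song \cite{Song} and Song--Sturm--Wang \cite{SSW} for slc limits. There the metrics on the smooth fibres exist by the Aubin--Yau theorem. In a general class, their existence is the first thing to be proved.

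\paragraph{Openness of the cscK condition}
Openness is known at smooth fibres \cite{LS} and at orbifold surfaces \cite{BR}. The closest result to Theorem~\ref{A} is that of Pan--T\^o--Trusiani \cite{PTT}, who treat a normal central fibre with klt singularities and also prove convergence of the metrics. They use the strong compactness of potentials of bounded entropy. This compactness fails beyond klt singularities: the measure defining the entropy has infinite mass, and energy can escape into the cusps. Theorem~\ref{A} covers all slc singularities, which is the class that K-semistability allows \cite{Oda}.

\paragraph{Metrics of Poincar\'e type}
The asymptotics of cscK metrics of Poincar\'e type were found by Auvray \cite{Auv}, and the Mabuchi functional at cone angle zero is studied in \cite{Xiao}. Feng \cite{Feng} constructs such metrics on blow-ups. Her first motivation is that they should arise as degenerations of compact canonical metrics, which was the starting point of this article.

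\paragraph{Strategy of the proof and outline of the article}
We do not analyse the energy that escapes into the cusps. Instead, we transfer a potential on $X_t$ to uniformly bounded potentials on fibres much closer to $X_0$.
\begin{itemize}
\item Section~\ref{setup} contains estimates on the fibres that are uniform in $t$.
\item In Section~\ref{reg} we replace a potential on $X_t$ by one with bounds polynomial in $1/|t|$. The new potential persists on all $X_\tau$ with $|\tau-t|\le|t|^B$.
\item Seen from the origin, this small disc has harmonic measure bounded below. In Sections~\ref{central} and~\ref{exist} we use it as boundary data for a Monge--Amp\`ere equation on the total space. Subharmonicity of the Mabuchi functional then gives Theorem~\ref{A}.
\item Section~\ref{glue} proves Theorem~\ref{B} by an independent gluing construction. Section~\ref{app} contains applications.
\end{itemize}

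\paragraph{Notation}
We put $dd^c=\ii\partial\bar\partial$ and $s(\om)=\tr_\om\Ric(\om)$. Constants $C$ depend only on the degeneration and on $\delta,C_0$, and subscripts show any further dependence. In particular, the exponents in bounds $|t|^{\pm C}$ never depend on the potentials. How small $|t|$ has to be may depend on all the parameters.

\section{Set up and uniform estimates}\label{setup}

\subsection{The functionals}
View a smooth Hermitian metric on $K_\X$ as a volume form $dV$ on $\X_{\rm reg}$. The form $\theta=dd^c\log dV$ is smooth on $\X$, so $\pm\theta\le C\Omega$. Define measures $\mu_t$ on the regular parts of the fibres by $\mu_t\wedge\ii\,dt\wedge d\bar t=dV$.

On $X_t$ or $Y_i$, let $\om$ be the restriction of $\Omega$, and let $\bar s=-n\int\theta\wedge\om^{n-1}/\int\om^n$. For bounded $\om$-psh functions put $\om_\vp=\om+dd^c\vp$ and
\begin{gather*}
E(\vp)=\frac1{n+1}\sum_{k=0}^n\int\vp\,\om_\vp^k\wedge\om^{n-k},\qquad
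\cR(\vp)=\sum_{k=0}^{n-1}\int\vp\,\theta\wedge\om_\vp^k\wedge\om^{n-1-k}+\bar sE(\vp),\\
H(\vp)=\int\log\frac{\om_\vp^n}{\mu_t}\,\om_\vp^n,\qquad M=H+\cR,\\
J(\vp)=\int\vp\,\om^n-E(\vp),\qquad I(\vp,u)=\int(\vp-u)(\om_u^n-\om_\vp^n).
\end{gather*}
Here $H=+\infty$ unless $\om_\vp^n$ is absolutely continuous. Let $\cH_t$ be the space of smooth K\"ahler potentials on $X_t$, and let $V=\int_{X_t}\om^n$. Under hypothesis (i), $\bar s$ takes the same value on $X_t$ and on every $Y_i$.

We use the following facts from \cite[\S1]{BBEGZ}. First, $J(\vp)\le I(\vp,0)\le(n+1)J(\vp)$, and $I$ satisfies the triangle inequality up to a dimensional constant. Next, $E(u)-E(\vp)\le\int(u-\vp)\om_\vp^n$, and if $u\ge\vp$ then
\begin{equation}\label{EI}
I(u,\vp)\le\int(u-\vp)\om_\vp^n\le(n+1)(E(u)-E(\vp)).
\end{equation}
Finally, put $\|df\|_u^2=\int\ii\partial f\wedge\bar\partial f\wedge\om_u^{n-1}$ and $\gamma=2^{1-n}$. Lemma 1.9 of \cite{BBEGZ} states that
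\begin{equation}\label{Hol}
\|d(\vp_1-\vp_2)\|_u^2\le C\,I(\vp_1,\vp_2)^{\gamma}\big(I(\vp_1,u)+I(\vp_2,u)\big)^{1-\gamma}.
\end{equation}

\subsection{A semistable model}
A base change $t\mapsto t^m$ preserves our hypotheses \cite[Lemma 7.6]{KM}, once we add $dd^c|t|^2$ to $\Omega$. By semistable reduction \cite{KKMS}, we may thus assume that there is a blow-up $p:\X'\to\X$ of an ideal cosupported in $X_0$, such that $\X'$ is smooth and $X_0'=\sum_kY_k$ is a reduced simple normal crossing divisor. We shrink $\Delta$ when necessary.

The index $i$ is reserved for the \emph{principal} components, which dominate a component of $X_0$. They resolve the normalizations $Y_i$ and carry the same functionals, so we use the same letter. Put $V_k=\int_{Y_k}\Omega^n$. This is positive exactly when $Y_k$ is principal.

Let $\sigma_k$ be a defining section of $Y_k$. After rescaling $t$, choose Hermitian metrics with $|\sigma_k|\le1$ and $\prod|\sigma_k|=|t|$. Their curvature forms $\Theta_k$ sum to zero. Put
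$$\ell=-\log|t|^2,\qquad \chi_k=-\frac{\log|\sigma_k|^2}{\ell},\qquad \varrho_k=\prod_{l\ne k}|\sigma_l|^2 .$$
On $X_t$ we have $\chi_k\ge0$, $\sum\chi_k=1$ and $dd^c\chi_k=\Theta_k/\ell$. We need three further objects.

\smallskip
(a) Since $p$ is a blow-up, there is a function $\xi=\sum b_k\log|\sigma_k|^2+\text{smooth}$ such that $\Omega+dd^c\xi$ extends from $\X'\setminus X_0'$ to a K\"ahler form $\Omega'$. Write $\om'=\Omega'|_{X_t}$. Along $X_t$ we have $|\xi|\le C\ell$ and, by the \L ojasiewicz inequality, $|t|^C\Omega'\le\Omega\le C\Omega'$.

\smallskip
(b) Let $\mu_t'=\om'^n/|d\pi|^2$. Here $|d\pi|^2$ is comparable to $\max_k\varrho_k$. Up to a smooth positive factor, $\mu_t=\prod|\sigma_k|^{2a_k}\mu_t'$. Log canonicity means that $a_k\ge0$, and $a_i=0$ for principal $i$. In coordinates with $\pi=z_0\cdots z_q$, on the region where $|z_0|$ is the smallest of $|z_0|,\dots,|z_q|$, the measure $\mu'_t$ is comparable to $|z_1\cdots z_q|^{-2}$ times Lebesgue measure in $z_1,\dots,z_n$. Hence $\varpi:=\pi_*\Omega'^{\,n+1}$ has density $O(\ell^n)$, so \emph{$\varpi$ has a bounded potential on $\Delta$}.

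\smallskip
(c) Let $Y_i^\circ\subset Y_i$ be the set of smooth points of $X_0$ over which $p$ is an isomorphism. There is a function $\psi_i$, smooth off $X_0'\setminus Y_i^\circ$ and tending to $-\infty$ along this set, with
$$\Omega+dd^c\psi_i\ge C^{-1}\Omega',\qquad -C\ell\le\psi_i\le C^{-1}\log\varrho_i-1,\qquad |d\psi_i|\le|t|^{-C}.$$
Indeed, take an $\Omega$-psh function $\phi$ on $\X$ with logarithmic poles along $X_0\setminus Y_i^\circ$ \cite[Lemma 2.1]{DP}, and put $\psi_i=\frac12\phi+\ep(\xi-b_i\log|t|^2)-C$ with $\ep$ small. Finally set
$$\psi=\max_i\psi_i,\qquad \tilde\mu_t=(-\psi)^{-n-2}\mu_t .$$
The local form of $\mu'_t$ shows that $\int(-\psi)\,d\tilde\mu_t\le C$.

\subsection{Estimates on the fibres}
Let $K_k=\{\varrho_k\ge\ep_0\}$ for a small fixed $\ep_0$. For an $\om$-psh function $u$ on $X_t$ put
$$c_k=c_k(u)=\sup_{K_k\cap X_t}u,\qquad \|c\|=\max_kc_k-\min_kc_k,\qquad \hat u=u-\sum_kc_k\chi_k.$$

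\begin{lem}\label{skoda}
There is $\alpha>0$ such that, with $N=1+\|c\|/\ell$,
$$\hat u\le CN,\qquad \int_{X_t}e^{-\alpha\hat u/N}\om'^n\le C.$$
For each smooth closed $(n,n)$-form $\Gamma$ near $X'_0$,
\begin{equation}\label{lin}
\int_{X_t}\chi_k\Gamma=\int_{Y_k}\Gamma+O(1/\ell),\qquad \int_{X_t}u\,\Gamma=\sum_kc_k\int_{Y_k}\Gamma+O(N).
\end{equation}
\end{lem}

\begin{proof}
The function $u'=\hat u/(CN)$ is $\om'$-psh and has $|c_k(u')|\le1$ for all $k$. Cover $X_0'$ by finitely many unit polydiscs in which $\pi$ is a multiple of $z_0\cdots z_q$. A psh function on the part of $X_t$ in a closed polydisc attains its maximum at a point where at most one of $|z_0|,\dots,|z_q|$ is less than $1$. This follows from the maximum principle on the annuli $z_az_b=\text{const}$. Such points lie in $\bigcup K_k$ if $\ep_0$ is small, so $u'\le C$. Each $Y_k\setminus\Sing X_0'$ is connected, so compactness of psh functions bounds $u'$ in $L^1$ locally away from $\Sing X_0'$.

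For the exponential bound we use finite projections, as in \cite{DGG}. Near a point of $X_0'$, a generic linear projection $\mathbb C^{n+1}\to\mathbb C^n$ makes each $X_t$ a branched cover of degree $q+1$ of a fixed ball. Add a local potential of $\Omega'$ to $u'$ so that it becomes psh and negative, and sum over the sheets. The result is negative and psh. It is bounded in $L^1$ on a small ball whose preimage avoids $\Sing X'_0$. The uniform Skoda theorem \cite{GZ} bounds its exponential integral, and the sum is at most each of its terms. Finally, $\om'^n$ is dominated by the sum of the Lebesgue measures pulled back by $n+1$ such projections.

By the Poincar\'e--Lelong formula,
$$dd^c\int_{X_t}\log|\sigma_k|^2\,\Gamma=2\pi\Big(\int_{Y_k}\Gamma\Big)\delta_0-\pi_*(\Theta_k\wedge\Gamma).$$
The last term has a bounded potential by (b). This gives the first formula in \eqref{lin}. The second follows because $\|\hat u\|_{L^1}\le CN$.
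\end{proof}

\begin{lem}\label{const}
If $u$ is bounded and $J(u)\le R$, then $\|du\|_\xi^2\le C_R\ell^{1-\gamma}$ and $\|c\|\le C_R\ell^{1-\gamma/2}$. In particular $N\le2$ for small $|t|$.
\end{lem}

\begin{proof}
Since $I(\xi,0)\le C\ell$, the first bound follows from \eqref{Hol}. Normalize $\max c_k=0$ and let $\chi=\sum c_k\chi_k$. Then \eqref{lin} gives
$$\|du\|_\xi^2\ge-\int(\chi+2\hat u)\,dd^c\chi\wedge\om'^{n-1}\ge\frac{2\pi}\ell\sum_{k<l}(c_k-c_l)^2\int_{Y_k\cap Y_l}\Omega'^{\,n-1}-\frac{CN\|c\|}\ell .$$
The sum is at least $C^{-1}\|c\|^2$ because $X_0'$ is connected.
\end{proof}

The next proof uses an envelope argument of Darvas--Di Nezza--Lu \cite{DDL}.

\begin{lem}\label{MT}
There is a constant $A$ such that $e^{A\psi_i}\mu_t\le C\om'^n$ and the following holds. Given $R,\lambda>0$, if $|t|$ is small and $\vp\in\cH_t$ has $J(\vp)\le R$, then
$$\int_{X_t}e^{-\lambda(\vp-c_i(\vp))+A\psi_i}\om'^n\le C_{R,\lambda}.$$
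\end{lem}

\begin{proof}
We may take $\lambda$ large. Let $u=c_i+\psi_i/\lambda$ and $g=(u-\vp)_+$. By Lemma~\ref{const},
$$\sum c_k\chi_k\ge c_i+\frac{\|c\|}\ell\log\varrho_i\ge u$$
for small $|t|$. So $g\le|\hat\vp|$ and $\int g\,\om^n\le C$. Apply \eqref{EI} to $\max(\vp,u)=\vp+g$, and use $E(\vp+g)\le\int(\vp+g)\om^n$. This gives
$$\int g\,\om_\vp^n\le(n+1)\Big(\int g\,\om^n+J(\vp)\Big)\le C_R .$$

Let $b=2\lambda/\alpha$, and let $P$ be the largest $\om$-psh function below $\min\{0,b(\vp-u)\}$. It has bounded Laplacian, and $\om_P^n$ is carried by the contact set \cite{DR}. Since $b\,\om_u\ge\om$, we have $\om_P\le b\,\om_\vp$ almost everywhere on the part of the contact set where $P<0$. Hence
$$\int(-P)\om^n\le\int(-P)\om_P^n\le b^{n+1}\int g\,\om_\vp^n\le C_{R,\lambda}.$$
Thus $J(P)\le C_{R,\lambda}$, and $c_i(P)\ge-C_{R,\lambda}$ because $Y_i$ is principal. By Lemma~\ref{const}, $P\ge\hat P+\log\varrho_i-C_{R,\lambda}$ for small $|t|$. Therefore
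$$e^{-\lambda(\vp-c_i)+\psi_i}\varrho_i^{\alpha/2}\le C_{R,\lambda}e^{-\alpha\hat P/2}.$$
We conclude by Lemma~\ref{skoda} and the bound $\psi_i\le C^{-1}\log\varrho_i$. The same bound gives $e^{A\psi_i}\mu_t\le C\om'^n$ for large $A$.
\end{proof}

\begin{lem}\label{ent}
For $\vp\in\cH_t$ and $r\ge1$ we have $\int_{\{\psi\le-r\}}\om_\vp^n\le C(1+J(\vp))r^{-1/2}$. Consequently $H(\vp)\ge-C(1+J(\vp))$. If $J(\vp),H(\vp)\le R$, then every bounded function $g$ satisfies
\begin{equation}\label{Jen}
\int g\,\om_\vp^n\le C_R+V\log\int e^g\,d\tilde\mu_t .
\end{equation}
\end{lem}

\begin{proof}
We have $\int|\psi|\om^n\le C$ by \eqref{lin}, since $c_i(\psi)=O(1)$ for principal $i$ and $|\psi|\le C\ell$. Let $u=r^{-1/2}\max(\psi,-r)$. The measure $\om_u^n$ is at most $\om^n$ plus a measure of mass $nVr^{-1/2}$. So $-E(u)\le\int(-u)\om_u^n\le C$. By concavity of $E$,
$$\int(-u)\om_\vp^n\le-E(u)+nJ(\vp),$$
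which gives the first claim. Hence $\int\log(-\psi)\,\om_\vp^n\le C(1+J(\vp))$. The entropy relative to $\tilde\mu_t$ therefore differs from $H(\vp)$ by at most $C(1+J(\vp))$. The other claims follow from Jensen's inequality.
\end{proof}

Hypothesis (i) enters through the following estimate.

\begin{lem}\label{Rcont}
If $\vp,v\in\cH_t$ have $J\le R$ and $|t|$ is small, then $|\cR(\vp)-\cR(v)|\le C+C_RI(\vp,v)^{\gamma/2}$. Moreover $M(0)\le C$.
\end{lem}

\begin{proof}
Let $\Gamma=n\theta\wedge\Omega^{n-1}+\bar s\,\Omega^n$. By (i), $\int_{Y_k}\Gamma=0$ for all $k$. So $\int\vp\,\Gamma$ and $\int v\,\Gamma$ are $O(1)$, by \eqref{lin} and Lemma~\ref{const}.

The quantity $\cR(\vp)-\cR(v)-\int(\vp-v)\Gamma$ is a fixed linear combination of terms $\int(\vp-v)\,dd^cf\wedge S$. Here $f\in\{\vp,v\}$, and $S$ is a product of $n-1$ forms among $\om,\om_\vp,\om_v,\theta$, with at most one factor $\theta$. Write $\theta=(\theta+C\om)-C\om$ and let $u=(\vp+v)/3$. By the Cauchy--Schwarz inequality each term is at most $C\|d(\vp-v)\|_u\|df\|_u$. Now apply \eqref{Hol}.

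Finally, $M(0)\le C+\ell\sum a_k\int\chi_k\om^n\le C$, because $a_kV_k=0$ for all $k$.
\end{proof}

\section{Regularization with polynomial bounds}\label{reg}

A \emph{bounded sequence} is a sequence $\vp_j\in\cH_{t_j}$ with $t_j\to0$ and $J(\vp_j),M(\vp_j)\le R$ for some $R$. By Lemma~\ref{Rcont} it has $H(\vp_j)\le C_R$. We omit the index $j$.

\begin{prop}\label{poly}
Let $(\vp)$ be a bounded sequence. For small $|t|$ there is $v\in\cH_t$ with
$$M(v)\le M(\vp)+C,\qquad I(\vp,v)\le1,\qquad \|v\|_{C^3(\om')}\le|t|^{-C},\qquad \om_v\ge|t|^C\om'.$$
The constants $C$ do not depend on $R$.
\end{prop}

\begin{proof}
Normalize $\max c_k(\vp)=0$, so that $\vp\le C$. Lemmas~\ref{const} and~\ref{MT} show that for each $\lambda$ and small $|t|$,
\begin{equation}\label{crude}
\int e^{-\lambda\vp}\om'^n\le|t|^{-C},
\end{equation}
with $C$ independent of $\lambda$.

\emph{Step 1: a smooth majorant.} Where $\pi=z_0\cdots z_q$, use $z_1,\dots,z_n$ as coordinates on $X_t$. This gives a finite atlas, with a partition of unity $\eta_a$ whose supports are at distance at least $|t|^C$ from the boundaries of the charts. In these charts $\om,\om',\mu_t$ and their inverses, as well as the $\eta_a$, are bounded by $|t|^{-C}$ with any fixed number of derivatives. Let $\phi_a$ be local potentials of $\Omega$, let $\varsigma_r$ be a radial mollifier, and put
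$$h=\sum_a\eta_a\big((\vp+\phi_a)*\varsigma_r-\phi_a\big),\qquad r=|t|^{C_1}.$$
Then $\vp\le h\le C$. The gradient bound of Lemma~\ref{const} gives $\int(h-\vp)\,d\mu_t\le|t|^{C_1-C}$.

Write $f=h-\vp$. For each $\lambda$,
$$\int(e^{\lambda f}-1)\,d\mu_t\le\lambda\Big(\int f\,d\mu_t\Big)^{1/2}\Big(\int e^{(2\lambda+1)f}d\mu_t\Big)^{1/2}.$$
By \eqref{crude} we can fix $C_1$, independently of $R$ and $\lambda$, so that this tends to zero. Then \eqref{Jen} gives $\limsup\int f\,\om_\vp^n\le C_R/\lambda$ for all $\lambda$. Hence
\begin{equation}\label{hclose}
\int(h-\vp)\,\om_\vp^n\to0 .
\end{equation}
Jensen's inequality for $\varsigma_r$ and \eqref{crude} give $h\ge-C\ell/\lambda-C_\lambda$ for all $\lambda$. So $\|h\|_\infty=o(\ell)$. Also $\|h\|_{C^k}\le|t|^{-C_k}$.

\emph{Step 2: an Aubin--Yau equation.} Following an idea of Berman \cite{Ber} (see also \cite{DZ}), we fix $\beta>1$ and solve
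$$\om_v^n=e^{\beta(v-h)}\mu_t .$$
The inequality $\int\log(\om_\vp^n/\om_v^n)\,\om_\vp^n\ge0$ reads $H(\vp)\ge\beta\int(v-h)\om_\vp^n$, while $H(v)=\beta\int(v-h)\om_v^n$. Subtracting and using $h\ge\vp$, we get
$$H(v)+\beta I(\vp,v)\le H(\vp)+\beta\int(h-\vp)\,\om_\vp^n .$$
By \eqref{hclose} the right side is eventually at most $H(\vp)+1$. Lemma~\ref{ent} gives $H(v)\ge-C_R-CI(\vp,v)$, so $I(\vp,v)\le C_R/(\beta-C)$. Choose $\beta$ large in terms of $R$. Lemma~\ref{Rcont} then gives the first two assertions.

\emph{Step 3: polynomial bounds.} We have $|\log(\om^n/\mu_t)|\le C\ell$. The maximum principle gives
$$\min h-C\ell/\beta\le v\le\max h+C\ell/\beta.$$
Since $\beta$ is fixed and $\|h\|_\infty=o(\ell)$, it follows that $|v|+\beta|v-h|\le C\ell$ for small $|t|$, with $C$ independent of $\beta$.

The curvature of $\om'$ is not bounded below, and we deal with this as in \cite{GP}. Let $e_a$ be an $\om'$-unitary frame and $\mathrm{II}$ the second fundamental form of $X_t\subset\X'$. The Gauss equation and the identity $\Ric(\om')=\Ric(\Omega')-dd^c\log|d\pi|^2$ on $X_t$ give
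$$\sum_b|\mathrm{II}(e_a,e_b)|^2=(dd^c\log|d\pi|^2)_{a\bar a}+O(1).$$
Hence $R_{a\bar ab\bar b}\ge-(C\om'+dd^c\log|d\pi|^2)_{a\bar a}$.

Let $T=\tr_{\om'}\om_v$, and let $\lambda_a$ be the eigenvalues of $\om_v$ with respect to $\om'$. The Aubin--Yau inequality is
$$\Delta_v\log T\ge\frac1T\Big(-\tr_{\om'}\Ric(\om_v)+\sum_{a,b}\frac{\lambda_b}{\lambda_a}R_{a\bar ab\bar b}\Big).$$
Here $-\Ric(\om_v)=\theta+\beta(\om_v-\om-dd^ch)\ge-|t|^{-C}\om'$. Since $\om_v=\om'+dd^c(v-\xi)$, we obtain for a fixed large $C_2$
$$\Delta_v\big(\log T+\log|d\pi|^2-C_2(v-\xi)\big)\ge\tr_{\om_v}\om'-nC_2-|t|^{-C}/T .$$
At a maximum point, either $T\le|t|^{-C}$, or $\tr_{\om_v}\om'\le C$ and so $T\le C\om_v^n/\om'^n\le|t|^{-C}$. The terms added to $\log T$ are $O(\ell)$. Therefore $|t|^C\om'\le\om_v\le|t|^{-C}\om'$ everywhere.

Let $S$ be the squared $\om_v$-norm of the difference of the connections of $\om_v$ and $\om'$. The pointwise inequalities in Calabi's third order estimate have coefficients that are polynomial in the eigenvalue bounds, in $\beta$, and in the $C^3$ norms of $h$ and of the background data. They thus read
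$$\Delta_vS\ge-|t|^{-C}(S+1),\qquad \Delta_vT\ge|t|^CS-|t|^{-C}.$$
The maximum principle for $S+|t|^{-C'}T$ gives $S\le|t|^{-C}$. On balls of radius $|t|^C$, after a linear change of coordinates, $\om_v$ is therefore $C^1$-close to the Euclidean metric. Schauder estimates on these balls give the $C^3$ bound.
\end{proof}

\section{Passing to the central fibre}\label{central}

\subsection{Approximation by functions on the total space}
Let $f$ be $\om$-psh on a principal component $Y_i$, and let $0<\ep<\frac12$. Then there are Lipschitz functions $f^m$ on $\X'$ such that
\begin{equation}\label{ext}
f^m|_{Y_i}\searrow f,\qquad u^m:=(1-\ep)f^m+\ep\psi_i\ \text{ is $\Omega$-psh on }\X'.
\end{equation}
To see this, let $\ep'$ be a small multiple of $\ep$. By \cite{BK}, $f$ is a decreasing limit of smooth $(\Omega+\ep'\Omega')$-psh functions on $Y_i$. Extend each of them smoothly and add a large multiple of $|\sigma_i|^2$. The result is $(\Omega+2\ep'\Omega')$-psh near $Y_i$. Extend it to $\X'$ by taking the maximum with $C^{-1}\ep'\log|\sigma_i|^2+C_m$, with $C_m$ large. The loss $2\ep'\Omega'$ is absorbed by $\ep\psi_i$.

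\begin{lem}\label{below}
Let $(v)$ be a bounded sequence. After passing to a subsequence, there is for each principal $i$ an $\Omega$-psh function $u_i$ on $\X'$ such that
\begin{enumerate}[(a)]
\item $u_i\le C$ near $X_0'$, and $c_i(u_i|_{X_\tau})\ge-C$ for small $\tau$;
\item $|u_i|+|du_i|\le|\tau|^{-C}$ along $X_\tau$ for small $\tau$;
\item $\int(u_i+c_i(v)-v)_+\,\om_v^n\le1$ for small $|t|$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemmas~\ref{skoda} and~\ref{const}, we may assume that $v-c_i(v)\to f$ in $L^1_{\rm loc}(Y_i^\circ)$. The limit is $\om$-psh on $Y_i$, with $f\le C$ and $\|f\|_{L^1}\le C$. Take $\lambda$ large and $\ep=2A/\lambda$, and let $u^m$ be as in \eqref{ext}. For large $m$ it satisfies (a) and (b), as $u^m=-\infty$ on the other components.

Put $g=(u^m+c_i(v)-v)_+$. Then
$$\int e^{\lambda g}d\tilde\mu_t\le C+C\int e^{\lambda(1-\ep)f^m-\lambda(v-c_i(v))}\,e^{A\psi_i}\om'^n .$$
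By Lemma~\ref{MT}, the last integrand is bounded in $L^2(e^{A\psi_i}\om'^n)$. These measures concentrate on $Y_i^\circ$. So as $t\to0$ the integral tends to $\int_{Y_i}e^{\lambda(1-\ep)f^m-\lambda f+A\psi_i}\om'^n$. As $m\to\infty$, this tends to $\int_{Y_i}e^{-2Af+A\psi_i}\om'^n$, which is at most $C_{R,2A}$ by Lemma~\ref{MT} and Fatou's lemma.

For large $m$, \eqref{Jen} now gives $\limsup\int g\,\om_v^n\le C_R/\lambda$, with $C_R$ independent of $\lambda$. Choose first $\lambda>C_R$ and then $m$, and put $u_i=u^m$.
\end{proof}

For uniformly bounded potentials no energy escapes, and hypothesis (ii) can be applied.

\begin{lem}\label{lsc}
Let $t_j\to0$ and $\vp_j\in\cH_{t_j}$, with $|\vp_j|\le\Lambda$ for some $\Lambda$. Then
$$\liminf\big(M(\vp_j)-\delta J(\vp_j)\big)\ge-C,$$
with $C$ independent of $\Lambda$.
\end{lem}

\begin{proof}
We may assume that $M(\vp_j)$ is bounded above, and that $\vp_j\to f_i$ in $L^1_{\rm loc}(Y_i^\circ)$ for each $i$. The limits are bounded and $\om$-psh on $Y_i$. By \eqref{Jen}, sets of small $\tilde\mu_{t_j}$-measure have uniformly small $\om_{\vp_j}^n$-measure.

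We claim that the convergence holds in capacity, locally on $Y_i^\circ$. Fix a compact set $K\subset Y_i^\circ$ and $0<r<1$. Apply \eqref{ext} to $f_i$, with $\ep(\Lambda+1+\max_K|\psi_i|)\le r/2$. Then
$$\limsup_j\tilde\mu_{t_j}\{\vp_j<u^m-r\}\le\tilde\mu_0\big(Y_i^\circ\cap\{f^m-f_i\ge r/2\}\big),$$
which tends to zero as $m\to\infty$. The comparison principle, applied to $\vp_j$ and $\max(u^m,-\Lambda)$, gives the standard bound
$$\mathrm{Cap}_\om\{\vp_j<u^m-2r\}\le C_\Lambda r^{-n}\int_{\{\vp_j<u^m-r\}}\om_{\vp_j}^n .$$
So near $K$ we have $\vp_j\ge f^m-3r$ outside a set of small capacity. Hartogs' lemma gives $\vp_j\le f^m+r$ there. Since $f^m\to f_i$ in capacity, the claim follows.

Hence the measures $\om_{\vp_j}^n$, and the integrands of $E$, $\cR$ and $J$, converge weakly on $\bigcup Y_i^\circ$ \cite{GZ}. Integration by parts gives $\int(-\psi)\,\om_{\vp_j}^k\wedge\om^{n-k}\le C_\Lambda$, so no mass is lost at the complement. Thus $\cR(\vp_j)$, $J(\vp_j)$ and $\int\log(-\psi)\,\om_{\vp_j}^n$ converge to the sums of the corresponding quantities for the $f_i$.

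Also $\tilde\mu_{t_j}\to\tilde\mu_0$ weakly, and relative entropy is lower semicontinuous in the pair of measures. So $\liminf H(\vp_j)\ge\sum H(f_i)$. Now apply (ii) to each $f_i$.
\end{proof}

\subsection{A Dirichlet problem}
The next lemma is a version for degenerating families of the subharmonicity of the Mabuchi functional \cite{BB}. We write $\Psi_\tau=\Psi|_{X_\tau}$ and $\ell(\tau)=-\log|\tau|^2$.

\begin{lem}\label{dir}
Let $\Sigma\subset\Delta$ be a compact smoothly bounded domain with $0$ in its interior. Let $v$ be a smooth family of K\"ahler potentials on the fibres near $\partial\Sigma$. There is $\Lambda=\Lambda(\Sigma,v)$ with the following property. For each small $\kappa>0$ there is a smooth function $\Psi$ on $\pi^{-1}(\Sigma\setminus\{0\})$, equal to $v$ over $\partial\Sigma$, such that $\Omega_\Psi:=\Omega+dd^c\Psi>0$ and
\begin{gather*}
|\Psi_\tau|\le\Lambda+C\kappa\ell(\tau),\qquad M(\Psi_\tau)\le C_{\Sigma,v,\kappa}+C\kappa\ell(\tau),\\
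dd^cM(\Psi_\tau)\ge-C\varpi,\qquad |dd^cE(\Psi_\tau)|\le C\varpi .
\end{gather*}
\end{lem}

\begin{proof}
Let $\Omega_\kappa=(1-\kappa)\Omega+\kappa\Omega'$, a K\"ahler form on $\X'$. Choose $L\ge1$ with $L\Omega_\kappa\ge\Ric(\Omega')$. We solve
\begin{equation}\label{MA}
(\Omega_\kappa+dd^c\Phi)^{n+1}=\ep\,e^{-L\Phi}\,\Omega'^{\,n+1}\ \text{ over }\Sigma,\qquad \Phi=v-\kappa\xi\ \text{ over }\partial\Sigma .
\end{equation}
The theorem of Guan--Li \cite[Theorem 1.1]{GL} gives a smooth admissible solution of such a problem, for any smooth positive right side depending on the point and on $\Phi$, provided that there is a smooth admissible subsolution.

Let $\underline\Phi=\eta\,(v-\kappa\xi)+\Lambda'\phi$. Here $\eta$ is a cut-off function on $\Sigma$, supported near $\partial\Sigma$ and equal to $1$ there, and $\phi$ is strictly subharmonic on $\Sigma$ and vanishes on $\partial\Sigma$. Then $\Omega_\kappa+dd^c\underline\Phi>0$ for a large $\Lambda'$ independent of $\kappa$. Modify $e^{-L\Phi}$ on $\{\Phi<\min\underline\Phi\}$ so that it is bounded and positive. Take $\ep$ so small that the modified right side is always less than both $(\Omega_\kappa+dd^c\underline\Phi)^{n+1}$ and $\Omega'^{\,n+1}/L$. The solution of the modified problem has $\Phi\ge\underline\Phi$ by the maximum principle, so it solves \eqref{MA}. It is bounded above independently of $\kappa$, since $\Delta_{\Omega'}\Phi\ge-C$.

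Put $\Psi=\Phi+\kappa\xi$, so that $\Omega_\Psi=\Omega_\kappa+dd^c\Phi$. The bound on $|\Psi|$ is clear, and $|\cR(\Psi_\tau)|\le C\|\Psi_\tau\|_\infty$. The form $\Omega_\Psi$ is smooth on $\X'$, so (b) and \eqref{lin} give
$$H(\Psi_\tau)\le C_{\Sigma,v,\kappa}+\ell(\tau)\sum_k a_k\int_{Y_k}\Omega_\kappa^n.$$
The last sum is $O(\kappa)$, as $a_kV_k=0$. This proves the bound on $M$.

Let $\Upsilon=dd^c\log\om_\Psi^n$ be the curvature of the metric that $\Omega_\Psi$ induces on the relative canonical bundle. Fibre integration gives
\begin{align*}
dd^cE(\Psi_\tau)&=\tfrac1{n+1}\pi_*(\Omega_\Psi^{n+1}-\Omega^{n+1}),\\
dd^cM(\Psi_\tau)&=\pi_*(\Upsilon\wedge\Omega_\Psi^n-\theta\wedge\Omega^n)+\bar s\,dd^cE(\Psi_\tau).
\end{align*}
It remains to bound $\pi_*(\Upsilon\wedge\Omega_\Psi^n)$ from below. Write $g$ for the components of $\Omega_\Psi$, and let $G=g_{\tau\bar\tau}-g^{\bar ba}g_{\tau\bar b}g_{a\bar\tau}>0$. Choose coordinates that are normal on the fibre at a given point, with $g_{\tau\bar b}=0$ there. Differentiating, as in \cite{Sch}, gives $\Upsilon_{\tau\bar\tau}=\Delta G+\sum|\partial_{\bar a}g_{\tau\bar b}|^2$, where $\Delta$ is the Laplacian of the fibre. Hence
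$$\Upsilon\wedge\Omega_\Psi^n\ge(\Delta G+G\tr_{\om_\Psi}\Upsilon)\,\om_\Psi^n\wedge\ii\,d\tau\wedge d\bar\tau .$$
Equation \eqref{MA} says that $G\,\om_\Psi^n=\ep e^{-L\Phi}\mu_\tau'$. So on each fibre
$$\Upsilon=(L\Omega_\kappa-\Ric\Omega')-L\om_\Psi-dd^c\log G,$$
and $\tr_{\om_\Psi}\Upsilon\ge-nL-\Delta\log G$. Since $\int G\,\Delta\log G\;\om_\Psi^n\le0$, we conclude that
$$\pi_*(\Upsilon\wedge\Omega_\Psi^n)\ge-L\,\pi_*\Omega_\Psi^{n+1}\ge-\varpi .\qedhere$$
\end{proof}

\section{Existence of solution}\label{exist}

\begin{prop}\label{key}
There are $\delta_1,C_1>0$ such that for every $R$ and all sufficiently small $t\neq0$,
$$M(\vp)\ge\delta_1J(\vp)-C_1\qquad\text{for all $\vp\in\cH_t$ with }J(\vp)\le R.$$
\end{prop}

\begin{proof}
It suffices to prove the inequality along a subsequence of each bounded sequence $(\vp)$. Let $(v)$ be given by Proposition~\ref{poly}. It is again a bounded sequence, and $J(\vp)\le C(J(v)+1)$, so it is enough to treat $v$. Take $u_i$ from Lemma~\ref{below} and write $c_i=c_i(v)$.

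Identify the fibres near $X_t$ with $X_t$ by the horizontal lift for $\Omega'$, whose derivatives are bounded by $|t|^{-C}$. This extends $v$ to these fibres. All the data have polynomial bounds. So there is a constant $B>2$, independent of $R$, such that for $|\tau-t|\le2|t|^B$ we have $v_\tau\in\cH_\tau$, and each of
$$M(v_\tau),\qquad E(v_\tau),\qquad \int_{X_\tau}(u_i+c_i-v_\tau)_+\,\om_{v_\tau}^n$$
differs from its value at $t$ by at most $1$.

Now fix a term of the sequence with $|t|$ small, and let
$$\Sigma=\{\tau:\ |\tau|\le|t|^{1/2},\ |\tau-t|\ge|t|^B\}.$$
Let $w$ be the harmonic function on $\Sigma$ equal to $1$ on the inner circle and $0$ on the outer one. Compare it with the Green function of the outer disc with pole at $t$. This shows that $w(0)\to1/(2B-1)$ as $t\to0$. Thus
\begin{equation}\label{harm}
w_0:=w(0)\ge1/(2B).
\end{equation}

Apply Lemma~\ref{dir} with boundary values $v$ on the inner circle and $0$ on the outer circle, and put
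$$\Psi'=\max\Big\{\Psi,\ \max_i\,(u_i+c_i\,w\circ\pi)\Big\}.$$
This function is $\Omega$-psh, so $dd^cE(\Psi'_\tau)\ge-C\varpi$. On the outer circle $\Psi'\le C$. On the inner circle, \eqref{EI} and Lemma~\ref{below}(c) give $E(\Psi'_\tau)\le E(v)+C$.

Each of the functions $M(\Psi_\tau)$, $-E(\Psi_\tau)$ and $E(\Psi'_\tau)$ is at most $C$ on the outer circle. Subtract $C\kappa\ell(\tau)$ from it and add a multiple of the bounded potential of $\varpi$. The result is subharmonic and bounded above on $\Sigma\setminus\{0\}$, so it obeys the maximum principle on $\Sigma$. For each small $\tau$ we use the solution $\Psi$ with $\kappa=1/\ell(\tau)$. We obtain potentials $\Psi_\tau\in\cH_\tau$, uniformly bounded as $\tau\to0$, such that for small $\tau$
\begin{equation}\label{three}
M(\Psi_\tau)\le w_0M(v)+C,\qquad E(\Psi_\tau)\ge w_0E(v)-C,\qquad E(\Psi'_\tau)\le w_0E(v)+C .
\end{equation}

By Lemma~\ref{below}(a), $c_i(\Psi'_\tau)\ge w_0c_i-C$ for small $\tau$. Apply \eqref{lin} with $\Gamma=\Omega^n$ to both $\Psi'_\tau$ and $v$. This gives
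$$J(\Psi'_\tau)\ge w_0\Big(\sum_iV_ic_i-E(v)\Big)-C\ge w_0J(v)-C .$$
Also $I(\Psi_\tau,\Psi'_\tau)\le C$, by \eqref{EI} and \eqref{three}. Hence $J(\Psi_\tau)\ge C^{-1}w_0J(v)-C$. Letting $\tau\to0$ and using Lemma~\ref{lsc}, we find
$$\delta\big(C^{-1}w_0J(v)-C\big)-C\le w_0M(v)+C .$$
Dividing by $w_0$ and using \eqref{harm} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Lemma~\ref{Rcont} we can choose $R$ with $\delta_1R-C_1\ge M(0)+1$ on all fibres. Apply Proposition~\ref{key} with $R+1$, and fix a small $t$.

By \cite{BDL}, $M$ extends to the finite energy space $\mathcal E^1(X_t)$ and is convex along geodesics. Moreover, every element of $\mathcal E^1$ is a $d_1$-limit of smooth potentials along which $M$ converges. Hence $M\ge M(0)+1$ on $\{J=R\}\subset\mathcal E^1$.

Let $E(\vp)=0$ and $J(\vp)>R$. The geodesic from $0$ to $\vp$ meets $\{J=R\}$ at $d_1$-distance at most $C_{R,t}$ from $0$. By convexity,
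$$M(\vp)\ge M(0)+d_1(0,\vp)/C_{R,t}.$$
As $M$ is bounded below on $\{J\le R\}$, it is coercive. By Chen--Cheng \cite{CC}, coercivity implies the existence of a cscK metric $\om_{\vp_t}$. By \cite{BB}, this metric minimizes $M$ and is unique up to automorphisms. Coercivity excludes a non-trivial orbit, so it is unique.

Since $M(\vp_t)\le M(0)$, we have $J(\vp_t)\le R$. Lemmas~\ref{ent} and~\ref{Rcont} then bound $|H(\vp_t)|$. Lemma~\ref{ent} also bounds the volume of the neighbourhood $\{\psi<-r\}$ of $\Sing X_0$ by $C_Rr^{-1/2}$.
\end{proof}

\section{Gluing metrics of Poincar\'e type}\label{glue}

We now assume the hypotheses of Theorem~\ref{B}, and take $\X'=\X$. Constants may depend on the metrics $\om_i$, whose common scalar curvature is $\bar s$. Being of Poincar\'e type means the following. Near $D_i=\{z=0\}$, the metric $\om_i=\om+dd^c\vp_i$ is quasi-isometric to the product of
$$\om_{\rm cusp}=\frac{\ii\,dz\wedge d\bar z}{|z|^2\log^2|z|^2}$$
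with a smooth metric, and all derivatives of $\vp_i$ of positive order are bounded for this product.

\subsection{The approximate solution}
Let $D$ be a connected component of $Y_i\cap Y_k$. Auvray \cite[Theorem 3.1]{Auv} proved that near $D$, with all derivatives,
\begin{equation}\label{auv}
\om_i=a\,\om_{\rm cusp}+\om_{D,i}+o(1),\qquad a=\frac2{\bar s_D-\bar s}>0 .
\end{equation}
Here $\om_{D,i}\in[\Omega|_D]$ is cscK, with scalar curvature $\bar s_D$. In particular, $a$ is the same on both sides of $D$.

By uniqueness \cite{BB} and the Matsushima--Lichnerowicz theorem, $\om_{D,k}$ is the pull-back of $\om_{D,i}$ by the time one flow of a holomorphic gradient field. The flow gives a geodesic of cscK potentials $\phi_y$, $0\le y\le1$, relative to $\Omega|_D$. We extend these potentials to a neighbourhood of $D$ by a smooth retraction.

Take coordinates $(z,z',w)$ with $t=zz'$ and $Y_i=\{z'=0\}$. On $X_t$ put
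$$\zeta=\log z,\qquad x=-\log|\sigma_k|^2,\qquad \rho=\frac\ell\pi\sin\frac{\pi x}\ell .$$
Then $\rho$ is comparable to $\min(x,\ell-x)$. We measure derivatives on the neck in quasi-coordinates $(\upsilon,w)$, where $\zeta=\zeta_0+\rho(\zeta_0)\upsilon$ and $|\upsilon|<1/10$. Define
$$\om_{\rm neck}=\om+dd^c\big(-a\log\rho+\phi_{x/\ell}\big).$$

In quasi-coordinates, replacing $x$ by $-2\operatorname{Re}\zeta$ and the smooth data by their restrictions to $D$ changes this form by $O(1/\rho)$, with all derivatives. After this replacement, $-a\,dd^c\log\rho=a\rho^{-2}\ii\,d\zeta\wedge d\bar\zeta$ is a hyperbolic metric of scalar curvature $-2/a$. The remaining part is the pull-back of $\om_{D,i}$ by the holomorphic map that applies the complexified flow for time $-2\zeta/\ell$. So the resulting metric is locally isometric to a product, of scalar curvature $\bar s_D-2/a=\bar s$. Hence $s(\om_{\rm neck})=\bar s+O(1/\rho)$.

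On $Y_i$, the function $f=\vp_i+a\log x-\phi_0$ has bounded derivatives of positive order, and $dd^cf\to0$ at $D$ by \eqref{auv}. In fact all its derivatives of positive order tend to zero. To see this, take a limit of $f$ minus constants along points tending to $D$. The limit is a pluriharmonic function on the product of a half-plane with $D$. It is invariant under imaginary translations, since the periods tend to zero. It is therefore affine in the real part of the half-plane coordinate and constant along $D$. Its hyperbolic gradient is bounded, so it is constant.

Choose $\ep=\ep(t)\to0$ with $\ep\ge\ell^{-1/2}$. Transport $\vp_i$ by the horizontal flow to the part of $X_t$ near $Y_i$ where $x\le2\ep\ell$ on each adjacent neck. There $|d\pi|\ge C^{-1}|t|^{2\ep}$, so the error made is $O(|t|^{1/2})$ in each $C^m$ norm. On the band $\ep\ell\le x\le2\ep\ell$, the potentials $\vp_i$ and $-a\log\rho+\phi_{x/\ell}$ differ by a constant plus a function of $C^m$ norm $O(\ep+\eta_m(\ep\ell))$. Here $\eta_m(x)\to0$ as $x\to\infty$.

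Subtract the constant and interpolate with a cut-off function. Do the same at both ends of every neck. This gives a K\"ahler form $\tilde\om_t$ on $X_t$. Its local potentials differ by constants, so $\tilde\om_t-\om$ is exact. In quasi-coordinates $\tilde\om_t$ is uniformly equivalent to the Euclidean metric, with bounded derivatives.

Let $\|\cdot\|_m$ be the $H^m$ norm of $\tilde\om_t$, and fix $m\ge2n+2$. The volume form on a neck is comparable to $\rho^{-2}dx\,d\arg z\,d\mathrm{vol}_D$. So each band has volume $O(1/\ep\ell)$, and
$$\|s(\tilde\om_t)-\bar s\|_m^2\le C\Big(\frac{\ep^2+\eta_{m+4}(\ep\ell)^2}{\ep\ell}+\frac1{(\ep\ell)^3}+|t|\Big).$$
If $\ep\to0$ slowly enough, this gives the first of the estimates
\begin{equation}\label{err}
\|s(\tilde\om_t)-\bar s\|_m=o(\ell^{-1/2}),\qquad \|f\|_{C^0}\le C\ell^{1/2}\|f\|_{n+1}.
\end{equation}
The second is the Sobolev inequality. It holds because a quasi-coordinate chart covers its image at most $C\ell$ times.

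\subsection{Linear theory}
Write $\|\cdot\|=\|\cdot\|_0$ and $\D\phi=\bar\partial\nabla^{1,0}\phi$.

\begin{lem}\label{gap}
For small $t$, every real function $\phi$ on $X_t$ satisfies $\|\nabla\phi\|\le C\|\D\phi\|$. If $\phi$ has mean zero on each $K_i\cap X_t$, then also $\|\phi\|\le C\|\nabla\phi\|$.
\end{lem}

\begin{proof}
The second claim follows from the Poincar\'e inequality on the $K_i$ and Hardy's inequality in $x$ on each half of each neck.

For the first, write a vector field on a neck as $Z=Z^0\partial_\zeta+\sum Z^b\partial_{w_b}$. Then $|Z|^2$ is comparable to $\rho^{-2}|Z^0|^2+\sum|Z^b|^2$. On an annulus $w=\text{const}$, regard $\rho$ as a function of $-2\operatorname{Re}\zeta$. Compactly supported functions on the annulus satisfy
$$\int\frac{|f|^2}{\rho^2}\le C\int|\partial_{\bar\zeta}f|^2,\qquad 2\int\frac{|f|^2}{\rho^4}\le\int\frac{|\partial_{\bar\zeta}f|^2}{\rho^2}.$$
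The first is Hardy's inequality. The second is the inequality $\int F_{\zeta\bar\zeta}|f|^2e^F\le\int|\partial_{\bar\zeta}f|^2e^F$ with $F=-2\log\rho$. Apply them to cut-offs of $Z^b$ and $Z^0$, and integrate in $w$. We get
$$\|Z\|\le C\|\bar\partial Z\|+C\|Z\|_{L^2(K)}$$
for a fixed compact set $K$ away from the double locus.

Suppose that $\|\nabla\phi_j\|=1$ and $\|\D\phi_j\|\to0$, with $t_j\to0$. By this estimate and ellipticity, $\nabla^{1,0}\phi_j$ subconverges on some $Y_i\setminus D_i$ to a non-zero holomorphic field $Z=\nabla^{1,0}\phi$ in $L^2(\om_i)$. Square integrability excludes poles of $Z^0$ and $Z^b$. So $Z$ extends to $Y_i$ and is tangent to $D_i$.

By Hardy's inequality, $\phi\in L^2$. For a holomorphic $1$-form $\nu$ on $Y_i$, the constant $\nu(Z)$ is a multiple of $\int\nu\wedge\bar\partial\phi\wedge\om_i^{n-1}$. This vanishes by Stokes' theorem on the complete manifold $Y_i\setminus D_i$. A holomorphic field on a compact K\"ahler manifold that annihilates all holomorphic $1$-forms has a zero \cite[Theorem 1]{LS}. This contradicts our hypothesis.
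\end{proof}

The linearization of the scalar curvature at $\tilde\om_t$ is
$$L\phi=-\Delta^2\phi-\langle\Ric,dd^c\phi\rangle=\operatorname{Re}\big(-\D^*\D\phi+\langle\partial s,\partial\phi\rangle\big),\qquad s=s(\tilde\om_t).$$
It has small eigenvalues, which come from functions that are nearly constant on each component. We account for them with the functions $\chi_c=\sum c_i\chi_i$, where $\sum c_i=0$. Since $dd^c(\ell\chi_c)=\sum c_i\Theta_i$, and $|dx|$ is comparable to $\rho$ on the necks, we have
\begin{equation}\label{chi}
\|\chi_c\|_{C^0}+\|dd^c(\ell\chi_c)\|_{m+2}\le C|c|,\qquad C^{-1}|c|^2\le\ell\|\nabla\chi_c\|^2\le C|c|^2 .
\end{equation}
Let $W\subset H^{m+4}$ be the space of functions with mean zero on each $K_i\cap X_t$.

\begin{prop}\label{inv}
For small $t$, the map $(\phi,c,b)\mapsto F=L(\phi+\ell\chi_c)-b$, where $\phi\in W$ and $b\in\mathbb R$, is an isomorphism onto $H^m$. Moreover $\|\phi\|_{m+4}+|c|+|b|\le C\|F\|_m$.
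\end{prop}

\begin{proof}
The map is Fredholm of index zero, so it suffices to prove the estimate. By \eqref{err}, $\|\nabla s\|=o(\ell^{-1/2})$ and $\|\nabla s\|_{C^0}=o(1)$. We pair $F$ with three functions, using \eqref{chi} each time.

Pairing with $1$ gives
$$|b|\le C\|F\|+o(1)(\|\phi\|_1+|c|).$$

Next we pair with $\chi_c$. Lemma~\ref{gap} gives
$$-\int\chi_cL(\ell\chi_c)=\ell\|\D\chi_c\|^2+o(|c|^2)\ge C^{-1}|c|^2.$$
Also $\int\chi_cL\phi=\int\phi L\chi_c+o(1)|c|\|\phi\|_1$, and $\|L\chi_c\|\le C|c|/\ell$. Hence
$$|c|\le C(\|F\|+|b|)+o(1)\|\phi\|_1 .$$

Finally, pairing with $\phi$ and using Lemma~\ref{gap} gives
$$C^{-1}\|\phi\|_1^2\le\|\D\phi\|^2\le C\|\phi\|(\|F\|+|c|+|b|)+o(1)\|\phi\|_1^2 .$$
Together these show that $\|\phi\|_1+|c|+|b|\le C\|F\|$. Elliptic estimates in quasi-coordinates give the bound in $H^{m+4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Put $\beta=dd^c(\phi+\ell\chi_c)$ and write
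$$s(\tilde\om_t+\beta)=s(\tilde\om_t)+L(\phi+\ell\chi_c)+Q(\beta).$$
The remainder $Q$ is a smooth function of $\beta,\nabla\beta,\nabla^2\beta$ that vanishes to second order. By the Sobolev inequality in \eqref{err},
$$\|Q(\beta)-Q(\beta')\|_m\le C\ell^{1/2}\big(\|\beta\|_{m+2}+\|\beta'\|_{m+2}\big)\|\beta-\beta'\|_{m+2},$$
as long as $\ell^{1/2}\|\beta\|_{m+2}$ and $\ell^{1/2}\|\beta'\|_{m+2}$ are small.

By Proposition~\ref{inv} and \eqref{err}, the equation $s(\tilde\om_t+\beta)=\bar s+b$ is a fixed point problem for a contraction of a ball of radius $o(\ell^{-1/2})$. Its solution has $\beta\to0$ in $C^3$. By Schauder estimates in quasi-coordinates, $\beta\to0$ in every $C^k$. So $\om_t=\tilde\om_t+\beta$ is cscK, and it inherits (i)--(iii) from $\tilde\om_t$.
\end{proof}

\section{Applications and discussions}\label{app}

\subsection{Proof of Corollary \ref{C}}
Let $g$ be a local coordinate on the curve, pulled back to $Y$, with $D=\{g=0\}$. Let $X_t$ be the double cover of $Y$ that is given by $u^2=g^2-t$ near $D$ and is trivial away from $D$. The total space $\X$ is smooth, and $X_0$ consists of two copies of $Y$ meeting transversally along $D$.

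Let $\om_Y$ be a K\"ahler form in the class of the given metric, and let $\eta$ be a cut-off function equal to $1$ near $D$. For small $\ep$, the form $\om_Y+\ep\,dd^c(\eta|u|^2)+dd^c|t|^2$ is K\"ahler near $X_0$. It restricts to the class $[\om_Y]$ on both copies. Apply Theorem~\ref{B} with the given metric on each copy. \qed

\subsection{Scope of the results}
The hypotheses of Theorem~\ref{A} hold whenever $\theta=\Omega$, that is, for stable degenerations with the canonical polarization. In that case $\cR(\vp)=I(\vp,0)-J(\vp)\ge J(\vp)/n$, and the proof of Lemma~\ref{ent} gives $H\ge-\ep J-C_\ep$ for every $\ep>0$. The theorem shows that in any other K\"ahler class, coercivity on the central fibre can take the place of the sign of the canonical bundle.

In Theorem~\ref{B} the double locus may be a projective space. The metrics on blow-ups in \cite[Theorem 1.1]{Feng} are thus admissible as pieces.

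Two questions are not settled here. In the generality of Theorem~\ref{A}, we have not identified the limit of the cscK metrics on $X_t$; this is done only in the setting of Theorem~\ref{B}. We also have not compared hypothesis (ii) of Theorem~\ref{A} with the existence of a metric of Poincar\'e type, and neither theorem is deduced from the other.

\end{document}
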